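\documentclass[12pt]{article}
\usepackage[top=1in,bottom=1in,left=1in,right=1in]{geometry}
\usepackage{amsmath,amssymb,amsfonts,amsthm}
\usepackage{mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\F}{\mathscr{F}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\id}{{\mathrm{id}}}

\title{Dynamically Coherent Partially Hyperbolic Systems\\ on Simply Connected Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct $C^1$-open sets of dynamically coherent partially hyperbolic diffeomorphisms on the product of six $3$-spheres. The examples are isotopic to the identity, have one-dimensional stable and unstable bundles, represent infinitely many leaf conjugacy classes, and have no smooth models. On other simply connected manifolds they can be made center bunched. The main ingredient is a flow on $S^3\times S^3\times S^3$ that is normally expanding to a codimension one foliation.
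\end{abstract}

\section{Introduction}

We show that a partially hyperbolic diffeomorphism of a simply connected closed manifold can have invariant center, center-stable and center-unstable foliations. We introduce the terminology with an example, which will also be our building block.

The matrix
\begin{equation}\label{eq:matrix}
	A_0=\begin{pmatrix}0&1&0\\0&1&1\\1&0&1\end{pmatrix}
\end{equation}
has characteristic polynomial $x(x-1)^2-1$. It has one real eigenvalue $e^{\lambda}>1$, and two complex eigenvalues of modulus $e^{-\lambda/2}$. Let
$$
	N=(\T^3\times\R)\big/\,(w,t+\lambda)\sim(A_0w,t)
$$
be its mapping torus. The flow of $\partial_t$ expands one direction at rate $1$ and contracts two directions at rate $1/2$.

The time-one map of this flow is \emph{partially hyperbolic}. For a diffeomorphism $f$ of a closed manifold $M$, this means that there are a $Df$-invariant splitting $TM=E^s\oplus E^c\oplus E^u$ into nonzero bundles and a Riemannian metric such that
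$$
	\|Df(v^s)\|<\min\{1,\|Df(v^c)\|\},\qquad \max\{1,\|Df(v^c)\|\}<\|Df(v^u)\|
$$
for all unit vectors $v^*\in E^*$ based at a common point. If the vectors may be based at different points, $f$ is \emph{absolutely} partially hyperbolic. The time-one map is also \emph{dynamically coherent}: the bundles $E^{cs}=E^s\oplus E^c$ and $E^{cu}=E^c\oplus E^u$ are tangent to invariant foliations. Their intersection is an invariant \emph{center foliation}, which in the example is the foliation by orbits.

Systems with center foliations are classified up to \emph{leaf conjugacy}. A leaf conjugacy from $f$ to $g$ is a homeomorphism $h$ that takes center leaves to center leaves and satisfies $h(f(L))=g(h(L))$ for every center leaf $L$. A \emph{smooth model} for $f$ is a $C^\infty$ partially hyperbolic diffeomorphism with a $C^\infty$ invariant center foliation that is leaf conjugate to $f$. Hammerlindl and Potrie \cite{HP} found algebraic models for the partially hyperbolic diffeomorphisms of $3$-dimensional non-toral nilmanifolds. Doucette \cite{Doucette} found smooth models for many \emph{fibered} systems over nilmanifolds, whose center leaves are the fibers of a bundle. DeWitt, Doucette and Wang \cite{DDW} continued that work.

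In all of these results the model is read off from the fundamental group, and there is good reason to expect that a center foliation forces this group to be large. Suppose that $\dim E^u=1$. Then the fundamental group is infinite in each of the following cases:
\begin{itemize}
\item $\dim M=3$, by Brin, Burago and Ivanov \cite{BBI,BI};
\item $f$ is the time-one map of an Anosov flow, by Verjovsky \cite{Verjovsky};
\item $f$ is dynamically coherent with compact center leaves, by Bohnet \cite{Bohnet} and De Martino and Martinchich \cite{DM}.
\end{itemize}
To our knowledge, every dynamically coherent example in the literature lives on a manifold with infinite fundamental group. Our main result shows that there is no general theorem of this kind.

\begin{thmx}\label{thm:main}
For every $k\geq1$ there is a $C^\infty$ flow on $(S^3)^6$ whose time-one map $f_k$ has the following properties.
\begin{enumerate}
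\item\label{it:ph} It is absolutely partially hyperbolic and dynamically coherent, and $\dim E^s=\dim E^u=1$. The bundles $E^{cs}$, $E^{cu}$ and $E^c$ are Lipschitz.
\item\label{it:robust} Every diffeomorphism $C^1$-close to $f_k$ is partially hyperbolic, dynamically coherent, and leaf conjugate to $f_k$.
\item\label{it:count} The center foliation of $f_k$ has exactly $k^2$ compact leaves. In particular, no two of the maps $f_k$ are leaf conjugate.
\item\label{it:nomodel} The map $f_k$ has no smooth model.
\end{enumerate}
\end{thmx}

\begin{remark}\hfill
\begin{itemize}
\item A Lipschitz bundle is tangent to at most one foliation, so the center foliation of $f_k$ is unique.
\item By \ref{it:count} and \ref{it:nomodel}, neither the finiteness of leaf conjugacy classes in an isotopy class nor the existence of smooth models extends to general dynamically coherent systems. By \ref{it:robust}, both failures persist under perturbation.
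\item The maps $f_k$ have proper repellers, so they are not transitive. We do not know whether a simply connected manifold can carry a transitive dynamically coherent system. We also do not obtain coherent examples on spheres.
\end{itemize}
\end{remark}

Much of the theory of partially hyperbolic systems assumes that the center direction is nearly isometric in comparison with the strong directions. Such an assumption does not restore a restriction on the fundamental group.

\begin{thmx}\label{thm:bunched}
For every $\varepsilon\in(0,1)$ there is a closed simply connected manifold on which the conclusions of Theorem~\ref{thm:main} hold, together with the following. For each $k$ there are a continuous Riemannian metric and $\mu>1$ such that, for unit vectors,
\begin{equation}\label{eq:rates}
	\|Df_k(v^s)\|=\mu^{-1},\qquad \mu^{-\varepsilon}\leq\|Df_k(v^c)\|\leq\mu^{\varepsilon},\qquad \|Df_k(v^u)\|=\mu .
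\end{equation}
\end{thmx}

For $\varepsilon<1/2$ these maps are center bunched in the sense of \cite{BW}. For $\varepsilon<1/r$ they are $r$-normally hyperbolic in the sense of \cite{HPS}. Taking products gives two corollaries.

\begin{corx}\label{cor:isotopy}
Let $g$ be any diffeomorphism of any closed manifold $W$. Then $\id\times g$ is isotopic to a dynamically coherent partially hyperbolic diffeomorphism of $(S^3)^6\times W$.
\end{corx}

\begin{corx}\label{cor:groups}
Let $G$ be a finitely presented group and let $p,q\geq 1$. There is a closed manifold with fundamental group $G$ that carries a center bunched, dynamically coherent partially hyperbolic diffeomorphism which is isotopic to the identity and has $\dim E^u=p$ and $\dim E^s=q$.
\end{corx}

The closest earlier result is due to Gogolev, Ontaneda and Rodriguez Hertz \cite{GORH}, who gave the first partially hyperbolic diffeomorphisms of simply connected manifolds. Their six-dimensional example lives on a $\T^2$-bundle over a simply connected base, and its center bundle is complementary to the fibers. That bundle is not tangent to any foliation, since a foliation complementary to the fibers would make the total space a product with $\T^2$.

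The proof of Theorem~\ref{thm:main} rests on the following result about codimension one foliations.

\begin{thmx}\label{thm:weak}
There are a $C^\infty$ flow $\varphi$ on $S^3\times S^3\times S^3$, a codimension one foliation $\F$ each of whose leaves is $\varphi$-invariant, and a nowhere vanishing Lipschitz $1$-form $\omega$ with $\ker\omega=T\F$, such that
$$
	\varphi_t^*\omega=e^t\omega\qquad\text{and}\qquad \|D\varphi_t|_{T\F}\|\leq Ce^{2|t|/3}
$$
for some constant $C$ and all $t\in\R$.
\end{thmx}

The foliation $\F$ is patterned on Reeb's foliation of $S^3=\partial(D^2\times D^2)$, with the circle replaced by the mapping torus $N$. We choose a simply connected manifold $V$ with $\partial V=N$, and work on
$$
	M=\partial(V\times V)=(N\times V)\cup_{N\times N}(V\times N).
$$
In each half, the expansion comes from the factor $N$, whose fundamental group is killed in the other half. The common boundary is a compact leaf with one-sided holonomy. By Haefliger's argument \cite{Haefliger}, some leaf has to have one-sided holonomy. In dimension three the center-stable and center-unstable foliations have no compact leaves \cite{HHUcompact}; see \cite{UresYu} for recent work on compact center-unstable leaves in $\T^4$.

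The difficulty is to make the compact leaf normally expanded by a smooth flow. We do this by running the suspension flow \emph{backward}, and slowly, along that leaf. The idea of a repelling hypersurface whose normal direction takes over the role of the strong bundle comes from the example of Rodriguez Hertz, Rodriguez Hertz and Ures \cite{HHU}; see also Hammerlindl \cite{Hammerlindl}.

Section~\ref{sec:prelim} describes the mapping tori that we use. We build the flow on $N\times V$ in Section~\ref{sec:piece} and glue such pieces in Section~\ref{sec:glue}. Section~\ref{sec:manifold} identifies $M$ and completes the proof of Theorem~\ref{thm:weak}. The maps in Theorems~\ref{thm:main} and~\ref{thm:bunched} are the products $\varphi_T\times\varphi_{-T}$, which are studied in Section~\ref{sec:proof}. The corollaries are proved in Section~\ref{sec:cor}, and plaque expansivity is checked in Section~\ref{sec:appendix}.

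\section{Preliminaries about Suspension Flows}\label{sec:prelim}

For a vector field $X$ on a Riemannian manifold with metric $\mathbf g$, define the \emph{rate} of a nonzero tangent vector $v$ by
$$
	r_X(v)=\frac{(\Lie_X\mathbf g)(v,v)}{2\,\mathbf g(v,v)} .
$$
It depends only on the $1$-jet of $X$ at the base point of $v$. If $\varphi$ is the flow of $X$, then
\begin{equation}\label{eq:rate}
	\frac{d}{dt}\log\|D\varphi_t(v)\|=r_X(D\varphi_t(v)).
\end{equation}

Fix $\theta\in(0,1)$. We call $A\in SL(d,\Z)$ \emph{$\theta$-admissible} if it is diagonalizable over $\C$, it has a simple eigenvalue $e^\lambda>1$, and its other eigenvalues have modulus in $[e^{-\theta\lambda},1]$. The matrix $A_0$ in \eqref{eq:matrix} is $\frac12$-admissible.

Let $A$ be $\theta$-admissible. Choose an inner product on $\R^d$ and an orthogonal invariant splitting $\R^d=E_0\oplus\dots\oplus E_r$ such that $A|_{E_i}$ is $e^{\chi_i\lambda}$ times an isometry. Here $E_0$ is the expanding eigenline, $\chi_0=1$, and $\chi_i\in[-\theta,0]$ for $i\geq1$. Write $w=w_0+\dots+w_r$ for the components of $w\in\R^d$. Let $e_0$ be a unit vector in $E_0$, and define the linear function $\xi$ by $w_0=\xi(w)e_0$.

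Let $N$ be the quotient of $\T^d\times\R$ by the map $(w,t)\mapsto(Aw,t-\lambda)$. The following vector fields, $1$-forms and metric are invariant under this map, so they are defined on $N$:
$$
	Z=\partial_t,\qquad U=e^{-t}e_0,\qquad \tau=dt,\qquad b=e^t\,d\xi,\qquad
	\mathbf g_N=dt^2+\sum_i e^{2\chi_it}\,|dw_i|^2 .
$$
The next lemma is immediate from these formulas.

\begin{lemma}\label{lem:N}\hfill
\begin{enumerate}
\item $\tau(Z)=b(U)=1$, \ $\tau(U)=b(Z)=0$, \ $d\tau=0$, \ and \ $db=\tau\wedge b$.
\item The rate $r_Z$ takes values in $[-\theta,1]$ on $TN$, and in $[-\theta,0]$ on $\ker b$.
\item The line $\{0\}\times\R$ projects to a closed curve $\gamma$ along which $b$ vanishes, and $\int_\gamma\tau=\lambda$.
\end{enumerate}
\end{lemma}

For Theorem~\ref{thm:bunched} we need small values of $\theta$.

\begin{lemma}\label{lem:units}
For every $\theta\in(0,1)$ there is a $\theta$-admissible matrix whose mapping torus $N$ is the boundary of a compact simply connected manifold.
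\end{lemma}

\begin{proof}
Take a totally real number field of degree $d\geq3$ with $1/(d-1)<\theta$, for instance $\Q(\cos(2\pi/p))$ with $p$ a large prime. By Dirichlet's unit theorem, the logarithmic embedding of its units is a lattice in the hyperplane $\{x_1+\dots+x_d=0\}$. So for every $s>0$ there is a unit $u$ whose image lies within a fixed distance of $s(d-1,-1,\dots,-1)$. Multiplication by $u^2$ on the ring of integers is a diagonalizable matrix in $SL(d,\Z)$ with positive eigenvalues. It is $\theta$-admissible when $s$ is large.

Let $e_0,\dots,e_{d-1}$ be an eigenbasis for this matrix, with eigenvalues $e^{\chi_i\lambda}$. The fields $Z$ and $e^{-\chi_it}e_i$ form a global frame on $N$. All Stiefel--Whitney and Pontryagin numbers of $N$ therefore vanish, and $N$ bounds a compact connected oriented manifold \cite{Wall}. This manifold has dimension at least $5$, so surgery on finitely many interior circles makes it simply connected.
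\end{proof}

\section{The flow on a single piece}\label{sec:piece}

Fix a $\theta$-admissible matrix with mapping torus $N$. Let $V$ be a compact connected manifold with nonempty boundary, each of whose boundary components is identified with $N$. We call $P=N\times V$ a \emph{piece}.

Choose disjoint collars $N\times[0,2)$ of the components of $\partial V$, with second coordinate $y$. Each gives a collar $N\times N\times[0,2)$ in $P$. The subscript $1$ refers to the first factor of $P$, and the subscript $2$ to the copy of $N$ in a collar of $V$. Thus $Z_1,U_1,\tau_1,b_1$ are defined on all of $P$, while $Z_2$ is defined on the collars. The \emph{core} of $P$ is the complement of the sets $\{y<1\}$.

Choose smooth functions $\eta,\psi,\rho,\sigma$ of $y\in(0,2)$ such that
\begin{itemize}
\item $\eta=y$, \ $\psi=y^{-\theta}$, \ $\rho=y^{1+\theta}/\theta$ \ and \ $\sigma=-\theta$ \ for $y\leq1/4$;
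\item $\psi=0$, \ $\rho=1$ \ and \ $\sigma=0$ \ for $y\geq1/2$;
\item $\rho>0$ everywhere, \ $\eta>0$ on $(0,1)$, \ and \ $\eta=0$ on $[1,2)$.
\end{itemize}
Put
\begin{equation}\label{eq:ac}
	a=1-\frac{\eta\rho'}{\rho},\qquad c=\eta\psi'-a\psi .
\end{equation}
All six functions are constant for $y\geq1$. We extend them by these constants to the interior of $V$, and define on the interior of $P$
$$
	\alpha=b_1-d\psi+\psi\,\tau_1,\qquad \omega=\rho\,\alpha,\qquad
	X=\eta\,\partial_y+aZ_1+cU_1+\sigma Z_2 .
$$

\begin{prop}\label{prop:piece}
The form $\omega$ and the vector field $X$ have the following properties.
\begin{enumerate}
\item\label{p:boundary} For $0<y\leq1/4$,
\begin{equation}\label{eq:boundary}
	X=y\,\partial_y-\theta(Z_1+Z_2),\qquad
	\omega=dy+\frac1\theta\left(y\,\tau_1+y^{1+\theta}b_1\right).
\end{equation}
In particular, $X$ extends smoothly to $P$, and $\omega$ extends to a $C^1$ form on $P$.
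\item\label{p:invariant} The form $\omega$ vanishes nowhere. In the interior of $P$ it is integrable, and it satisfies $\omega(X)=0$ and $\Lie_X\omega=\omega$.
\item\label{p:core} At every point of the core, $\omega=b_1$, and $X$ has the same $1$-jet as $Z_1$.
\item\label{p:noncompact} No leaf of $\ker\omega$ in the interior of $P$ is compact.
\end{enumerate}
\end{prop}

\begin{proof}
For $y\leq1/4$, \eqref{eq:ac} gives $a=1-(1+\theta)=-\theta$ and $c=-\theta y^{-\theta}+\theta y^{-\theta}=0$. There we also have $\alpha=b_1+\theta y^{-1-\theta}dy+y^{-\theta}\tau_1$. This proves \ref{p:boundary}.

The form $\omega$ is nonzero in the interior because $\alpha(U_1)=1$, and it equals $dy$ on the boundary. By Lemma~\ref{lem:N},
$$
	d\alpha=\tau_1\wedge b_1+d\psi\wedge\tau_1=\tau_1\wedge\alpha ,
$$
so $\ker\alpha$ is integrable. Next, $\alpha(X)=c-\eta\psi'+a\psi=0$. By Cartan's formula, $\Lie_X\alpha=\tau_1(X)\,\alpha=a\alpha$. Hence
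$$
	\Lie_X\omega=\left(\frac{\eta\rho'}{\rho}+a\right)\omega=\omega .
$$
This proves \ref{p:invariant}.

For $y\geq1/2$ we have $\omega=b_1$ and $X=Z_1+\eta\,\partial_y$. The function $\eta$ and its derivative vanish on $[1,2)$, which gives \ref{p:core}.

Finally, let $v(s)$ be a smooth path in the interior of $V$, and let $p\in N$. Let $p(s)$ be the image of $p$ under the flow of $U$ for time $\psi(v(s))-\psi(v(0))$. The path $(p(s),v(s))$ is tangent to $\ker\alpha$. So every leaf projects onto the interior of $V$, which is not compact. This proves \ref{p:noncompact}.
\end{proof}

The next lemma shows that the boundary components fit in as leaves.

\begin{lemma}\label{lem:chart}
Every point of $\partial P$ has a neighborhood in $P$ on which there is a $C^1$ function $F$, smooth where $y>0$, such that $F=0$ on $\partial P$ and $dF=m\,\omega$ for a continuous function $m>0$.
\end{lemma}

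\begin{proof}
Locally, $t$ and $\xi$ are functions on the first factor $N$. For small $y>0$ the function $Q=e^{-t}y^{-\theta}-\xi$ is positive, and $dQ=-e^{-t}\alpha$. Put
$$
	F=Q^{-1/\theta}=y\left(e^{-t}-\xi y^{\theta}\right)^{-1/\theta}.
$$
Since $\alpha=\theta y^{-1-\theta}\omega$, we get
$$
	dF=e^{-t}\left(e^{-t}-\xi y^{\theta}\right)^{-1-1/\theta}\,\omega .
$$
Both $F$ and $dF$ extend continuously to $y=0$, with $F=0$ and $m=e^{t/\theta}$ there.
\end{proof}

\section{Gluing the pieces}\label{sec:glue}

Now suppose that $\partial V=N$. Let $M=\partial(V\times V)$, with the corners rounded. The following is the general form of Theorem~\ref{thm:weak}.

\begin{prop}\label{prop:glue}
For every $k\geq1$ there are a $C^\infty$ flow $\varphi$ on $M$, a nowhere vanishing Lipschitz $1$-form $\omega$, and a foliation $\F$ with smooth leaves and $T\F=\ker\omega$, with the following properties.
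\begin{enumerate}
\item\label{g:form} The flow preserves every leaf of $\F$, and $\varphi_t^*\omega=e^t\omega$.
\item\label{g:growth} For every $\theta'>\theta$ there is $C$ such that $\|D\varphi_t|_{T\F}\|\leq Ce^{\theta'|t|}$ for all $t\in\R$.
\item\label{g:compact} The foliation $\F$ has exactly $k$ compact leaves.
\item\label{g:charts} There are $C_0$ and a finite cover of $M$ by foliation charts whose plaques are the level sets of Lipschitz functions $F_i$. Off the compact leaves, $F_i$ is smooth and $dF_i=m_i\omega$ with $C_0^{-1}\leq m_i\leq C_0$.
\item\label{g:holonomy} One compact leaf is $K=N\times N$, with a transverse coordinate $y$ such that the following holds. Loops in the first factor have trivial holonomy on the side $y<0$, and loops in the second factor have trivial holonomy on the side $y>0$. On the opposite side, the loop $\gamma$ in either factor has holonomy $y\mapsto e^{-\lambda/\theta}y$.
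\end{enumerate}
\end{prop}

\begin{proof}
Let $P_0$ and $P_k$ be copies of $N\times V$. For $0<j<k$ let $P_j=N\times(N\times I)$, where $I$ is a closed interval. Each is a piece, and each boundary component is $N\times N$. Glue these pieces in a chain, using the collars to define the smooth structure. Use the identity of $N\times N$ for every gluing except the last one, between $P_{k-1}$ and $P_k$, where the two factors are exchanged. The middle pieces only lengthen a collar of $P_0$, so the result is diffeomorphic to
$$
	(N\times V)\cup_{N\times N}(V\times N)=M .
$$
We call the $k$ gluing hypersurfaces \emph{walls}. Near a wall, extend the collar coordinate $y$ of one side to the other side as minus the collar coordinate of that side.

\medskip
\noindent\emph{The flow and the foliation.}
The vector field in \eqref{eq:boundary} is unchanged by $y\mapsto-y$ and by exchanging the factors. So the vector fields on the pieces form a $C^\infty$ vector field $X$ on $M$. Let $\varphi$ be its flow.

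On $P_j$, let $\omega$ be $(-1)^j$ times the form of Section~\ref{sec:piece}. By \eqref{eq:boundary}, the definitions on the two sides of a wall agree along the wall. So $\omega$ is continuous and $C^1$ on each piece, hence Lipschitz.

Let $\F$ consist of the walls and of the leaves of $\ker\omega$ in the interiors of the pieces. Near a point of a wall, take the functions from Lemma~\ref{lem:chart} on the two sides, multiplied by the same signs $(-1)^j$. They join to a Lipschitz function $F$ that vanishes on the wall, with $dF=m\omega$ off the wall and $m$ bounded between positive constants. In particular $\partial_yF$ has constant sign and is bounded away from $0$. Replacing the coordinate $y$ by $F$ therefore gives a bi-Lipschitz foliation chart for $\F$. Away from the walls, Frobenius' theorem gives smooth charts. This proves that $\F$ is a foliation and proves \ref{g:charts}.

The field $X$ is tangent to the walls, and to the smooth foliation in their complement, so $\varphi$ preserves every leaf. Proposition~\ref{prop:piece} gives $\varphi_t^*\omega=e^t\omega$ off the walls, and the identity extends to the walls by continuity. The same proposition shows that the walls are the only compact leaves. This proves \ref{g:form} and \ref{g:compact}.

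\medskip
\noindent\emph{Growth along the leaves.}
Give each piece the product of $\mathbf g_N$ with a metric on its second factor that equals $\mathbf g_N+dy^2$ on the sets $\{y\leq1\}$. These metrics glue to a smooth metric on $M$. Let $v\in T\F$ be nonzero.

If $v$ is based on a wall, then it is tangent to the wall, where $X=-\theta(Z_1+Z_2)$. By Lemma~\ref{lem:N}, $r_X(v)\in[-\theta,\theta^2]$. If $v$ is based in a core, then $v\in\ker b_1$, and $r_X(v)=r_{Z_1}(v)\in[-\theta,0]$. So $|r_X|\leq\theta$ on $T\F$ over the walls and the cores.

The bundle $T\F$ is continuous. Given $\theta'>\theta$, there is therefore $\delta>0$ such that $|r_X|\leq\theta'$ on $T\F$ outside the union $B$ of the sets $\{\delta\leq y\leq1-\delta\}$ in the collars. An orbit that meets $B$ stays in one set $\{0<y<1\}$ for all time, and there $\dot y=\eta(y)>0$. So the total time that any orbit spends in $B$ is at most
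$$
	T_0=\int_\delta^{1-\delta}\frac{dy}{\eta(y)}<\infty .
$$
By \eqref{eq:rate}, \ref{g:growth} holds with $C=\exp(T_0\max|r_X|)$.

\medskip
\noindent\emph{Holonomy.}
Let $K$ be the last wall, with $y>0$ on the side of $P_{k-1}$. Near $K$, the foliation is given by
$$
	dy+\tfrac1\theta\left(y\tau_1+y^{1+\theta}b_1\right)=0\quad(y>0),\qquad
	dy+\tfrac1\theta\left(y\tau_2-|y|^{1+\theta}b_2\right)=0\quad(y<0).
$$
The first equation does not involve the second factor, and the second does not involve the first. Along $\gamma$ in the remaining factor, each reduces to $dy=-y\,dt/\theta$. This proves \ref{g:holonomy}.
\end{proof}

\section{Identifying the manifold}\label{sec:manifold}

\begin{lemma}\label{lem:sc}
If $V$ is simply connected and $\partial V=N$, then $M=\partial(V\times V)$ is simply connected.
\end{lemma}

\begin{proof}
Let $\Gamma=\pi_1(N)$. By van Kampen's theorem, $\pi_1(M)$ is the pushout of the two projections $\Gamma\times\Gamma\to\Gamma$. An element $g$ of the first copy of $\Gamma$ is the image of $(g,1)$, which is trivial in the second copy. The same holds with the copies exchanged, so the pushout is trivial.
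\end{proof}

For the matrix $A_0$ we can determine the diffeomorphism type. We use two known results.
\begin{itemize}
\item The matrix $A_0$ belongs to the family studied by Cappell and Shaneson \cite{CS}. Surgery on the circle $\gamma$ in its mapping torus, with a suitable framing, gives a manifold diffeomorphic to $S^4$ (Aitchison and Rubinstein \cite{AR}; see also Akbulut \cite{Akbulut}).
\item Every smoothly embedded $2$-sphere in $S^4$ bounds a smoothly embedded $3$-disk in $D^5$ (Kervaire \cite{Kervaire}).
\end{itemize}

\begin{prop}\label{prop:spheres}
The mapping torus $N$ of $A_0$ bounds a compact simply connected $5$-manifold $V$ such that $\partial(V\times V)$ is diffeomorphic to $S^3\times S^3\times S^3$.
\end{prop}

\begin{proof}
Reversing the surgery on $\gamma$, we obtain $N$ from $S^4$ by surgery on a $2$-sphere. Let $V$ be $D^5$ with the corresponding $3$-handle attached. Then $\partial V=N$, and $V$ is homotopy equivalent to $S^3$.

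The attaching sphere bounds a $3$-disk in $D^5$. Together with the core of the handle, this disk forms an embedded $3$-sphere $\Sigma$ in the interior of $V$. Collapsing $D^5$ to a point shows that $\Sigma\hookrightarrow V$ is a homotopy equivalence. The normal bundle of $\Sigma$ has rank two, so it is trivial.

Hence $\Sigma\times\Sigma$ has a tubular neighborhood $D\cong S^3\times S^3\times D^4$ in $V\times V$, and $D\hookrightarrow V\times V$ is a homotopy equivalence. Let $Y$ be the complement of the interior of $D$. It is a $10$-dimensional cobordism from $\partial D=S^3\times S^3\times S^3$ to $\partial(V\times V)$. It is simply connected because $\Sigma\times\Sigma$ has codimension $4$. Both boundary components are simply connected, by Lemma~\ref{lem:sc}. By excision,
$$
	H_*(Y,\partial D)=H_*(V\times V,D)=0 .
$$
By Smale's $h$-cobordism theorem \cite[Theorem 9.1]{Milnor}, $Y$ is a product.
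\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weak}]
Apply Proposition~\ref{prop:glue} to $A_0$ and the manifold $V$ from Proposition~\ref{prop:spheres}, with $\theta=1/2$ and $\theta'=2/3$.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:bunched}}\label{sec:proof}

For Theorem~\ref{thm:main}, take $\theta=1/2$, $\varepsilon=3/4$, and $V$ as in Proposition~\ref{prop:spheres}. For Theorem~\ref{thm:bunched}, take $\theta<\varepsilon$ and $V$ as in Lemma~\ref{lem:units}. In both cases $M=\partial(V\times V)$ is simply connected. In the first case $M\times M\cong(S^3)^6$. Fix $k$, fix $\theta'\in(\theta,\varepsilon)$, and let $\varphi$, $\F$, $\omega$, $C$ and $C_0$ be given by Proposition~\ref{prop:glue}.

We first find the unstable direction. This is the usual graph transform argument, used in a similar way in \cite[Section 4]{Doucette}.

\begin{lemma}\label{lem:unstable}
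There is a continuous vector field $R$ on $M$ with $\omega(R)=1$ and $(\varphi_t)_*R=e^tR$ for all $t$.
\end{lemma}

\begin{proof}
The continuous vector fields $R$ with $\omega(R)=1$ form a nonempty complete metric space under the uniform distance. The maps $\Gamma_t(R)=e^{-t}(\varphi_t)_*R$ preserve this space, because $\varphi_t^*\omega=e^t\omega$. The difference of two such fields is tangent to $\F$. So for $t>0$ the Lipschitz constant of $\Gamma_t$ is at most $Ce^{-(1-\theta')t}$. For large $t$, the map $\Gamma_t$ is a contraction and has a unique fixed point. The maps $\Gamma_s$ commute with $\Gamma_t$, so all of them fix this point.
\end{proof}

Choose $T$ so large that
\begin{equation}\label{eq:T}
	Ce^{\theta'T}\leq e^{\varepsilon T}\qquad\text{and}\qquad e^T\geq2C_0^2 ,
\end{equation}
and set
$$
	f_k=\varphi_T\times\varphi_{-T}:M\times M\to M\times M .
$$
This is the time-one map of the $C^\infty$ flow $\varphi_{Tt}\times\varphi_{-Tt}$. We verify the four conclusions in turn.

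\subsection{Partial hyperbolicity and coherence}

Keep the metric on $T\F$, declare $R$ to be a unit vector orthogonal to $T\F$, and give $M\times M$ the product metric. The splitting
$$
	E^s=0\oplus\R R,\qquad E^c=T\F\oplus T\F,\qquad E^u=\R R\oplus0
$$
is $Df_k$-invariant. By Lemma~\ref{lem:unstable}, Proposition~\ref{prop:glue}(\ref{g:growth}) and \eqref{eq:T}, it satisfies \eqref{eq:rates} with $\mu=e^T$. Since $\varepsilon<1$, the map $f_k$ is absolutely partially hyperbolic. The strict inequalities in the definition persist for a nearby smooth metric.

The bundles $E^{cs}=T\F\oplus TM$, $E^{cu}=TM\oplus T\F$ and $E^c$ are Lipschitz. They are tangent to the invariant foliations
\begin{equation}\label{eq:foliations}
	\F\times M,\qquad M\times\F,\qquad \F\times\F ,
\end{equation}
respectively. This proves conclusion~\ref{it:ph}. A leaf of $\F\times\F$ is compact exactly when both of its factors are compact, which proves conclusion~\ref{it:count}.

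\subsection{Perturbations}

An invariant foliation $\mathscr L$, with $C^1$ leaves and continuous tangent bundle, is \emph{normally hyperbolic} if $T\mathscr L$ is the middle bundle of a partially hyperbolic splitting, where one of the two outer bundles may now be zero. Plaque expansivity is recalled in Section~\ref{sec:appendix}.

\begin{theorem}[{\cite[Theorem 7.1]{HPS}}]\label{thm:HPS}
Let $\mathscr L$ be a normally hyperbolic, plaque expansive foliation for a diffeomorphism $f$ of a closed manifold. Every diffeomorphism $f'$ that is $C^1$-close to $f$ preserves a foliation $\mathscr L'$ whose tangent bundle is close to $T\mathscr L$, and $(f',\mathscr L')$ is leaf conjugate to $(f,\mathscr L)$.
\end{theorem}

The three foliations \eqref{eq:foliations} are normally hyperbolic, and they are plaque expansive by Proposition~\ref{prop:plaque}. A diffeomorphism $f'$ close to $f_k$ is partially hyperbolic, and its bundles $E^{cs}$, $E^{cu}$, $E^c$ are the only invariant bundles close to those of $f_k$. Applying Theorem~\ref{thm:HPS} to each of the three foliations proves conclusion~\ref{it:robust}.

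\subsection{There is no smooth model}

Call a $C^\infty$ germ of a diffeomorphism of $(\R^2,0)$ \emph{flat} if it has the same Taylor series as the identity. Flat germs form a group.

\begin{lemma}\label{lem:flat}
Let $H$ be a group of flat germs with a finite generating set $S=S^{-1}$. Let $G$ be a $C^1$ germ of a diffeomorphism of $(\R^2,0)$ with $GHG^{-1}=H$, and suppose that $0$ is a hyperbolic saddle of $G$. Then there are points $q\neq0$, arbitrarily close to $0$, that are fixed by every element of $S$.
\end{lemma}

\begin{proof}
Choose representatives of the germs, and put $\phi(q)=\max_{h\in S}|h(q)-q|$. All estimates below hold on a fixed small neighborhood of $0$.

For a word $w=h_1\cdots h_\ell$ in $S$ we have
$$
	|w(q)-q|\leq\sum_{j=1}^{\ell}\left|h_1\cdots h_{j-1}(h_j(q))-h_1\cdots h_{j-1}(q)\right|\leq C_w\,\phi(q),
$$
because the partial products are Lipschitz. Each $h\in S$ equals $G^{-1}w_hG$ for some word $w_h$. Since $G^{-1}$ is Lipschitz, there is a constant $C_1$ with
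$$
	\phi(q)\leq C_1\,\phi(G(q)).
$$

Let $q\neq0$ be a point of the local stable manifold of $G$. Then $|G^n(q)|\leq C_2\nu^n$ for some $\nu<1$. Choose $m$ with $C_1\nu^m<1$. Flatness gives $\phi(z)\leq C_3|z|^m$, so
$$
	\phi(q)\leq C_1^n\,\phi(G^n(q))\leq C_3C_2^m\,(C_1\nu^m)^n\longrightarrow0 .
$$
Thus $\phi(q)=0$.
\end{proof}

Let $K$ be the leaf from Proposition~\ref{prop:glue}(\ref{g:holonomy}). Then $L=K\times K$ is a compact $f_k$-invariant center leaf, with transverse coordinates $(y,y')$. Its fundamental group is the product of four copies of $\pi_1(N)$. By Proposition~\ref{prop:glue}(\ref{g:holonomy}), its holonomy has two properties.
\begin{enumerate}
\item[(a)] Each of the four factors acts trivially on one of the open half-planes $\{\pm y>0\}$, $\{\pm y'>0\}$.
\item[(b)] Near the origin, the holonomies of the four copies of $\gamma$ have no common fixed point other than the origin.
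\end{enumerate}

Suppose that $g$ is a smooth model for $f_k$. Let $L'$ be the image of $L$ under the leaf conjugacy. It is a compact $g$-invariant center leaf. Fix $p\in L'$ and a smooth transversal at $p$, identified with $(\R^2,0)$. The holonomy group $H$ of $L'$ is a finitely generated group of $C^\infty$ germs, and it is topologically conjugate to the holonomy group of $L$.

By (a), $H$ is generated by germs each of which is the identity on an open set whose closure contains $0$. Such a germ is flat. So all elements of $H$ are flat.

Let $G$ be the germ obtained by applying $g$ and then returning to the transversal by holonomy along a path in $L'$ from $g(p)$ to $p$. Since $g$ preserves the foliation, $GHG^{-1}=H$. Every element of $H$ has derivative the identity, so linear holonomy trivializes the normal bundle of $L'$. In this trivialization, $Dg$ acts by the constant matrix $DG(0)$. The normal bundle has rank two and is isomorphic to $E^s_g\oplus E^u_g$, and $L'$ is compact. So $DG(0)$ has one contracting and one expanding eigenvalue.

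Apply Lemma~\ref{lem:flat} with a generating set that contains the holonomies of the four copies of $\gamma$. Its conclusion contradicts (b). This proves conclusion~\ref{it:nomodel}, and completes the proof of Theorems~\ref{thm:main} and~\ref{thm:bunched}. \qed

\section{Corollaries of the main theorems}\label{sec:cor}

\begin{proof}[Proof of Corollary~\ref{cor:isotopy}]
The map $f_1$ of Theorem~\ref{thm:main} satisfies \eqref{eq:rates} with $\varepsilon=3/4$. Choose $n$ so large that $\mu^n$ exceeds both $\|Dg\|$ and $\|Dg^{-1}\|$. Then $f_1^n\times g$ is partially hyperbolic, with center bundle $E^c\oplus TW$. The products of the foliations \eqref{eq:foliations} with $W$ are invariant, so the map is dynamically coherent. It is isotopic to $\id\times g$ because $f_1$ is the time-one map of a flow.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:groups}]
Take $M$, $\varphi$ and $T$ as in Section~\ref{sec:proof}, with $\varepsilon<1/2$. Let $W$ be a closed manifold with fundamental group $G$. On $M^p\times M^q\times W$, let $f$ act by $\varphi_T$ on the first $p$ factors, by $\varphi_{-T}$ on the next $q$ factors, and by the identity on $W$.

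Let $E^u$ and $E^s$ be spanned by the copies of $R$ in the first and second groups of factors. Let $E^c$ be the sum of $TW$ and all the copies of $T\F$. This splitting satisfies \eqref{eq:rates}, so $f$ is partially hyperbolic and center bunched. The bundles $E^{cs}$ and $E^{cu}$ are tangent to the invariant foliations $\F^p\times M^q\times W$ and $M^p\times\F^q\times W$. Finally, $f$ is isotopic to the identity, and the fundamental group is $G$ because $M$ is simply connected.
\end{proof}

\section{Appendix: Plaque Expansivity}\label{sec:appendix}

Let $\mathscr L$ be an $f$-invariant foliation. A $\delta$-pseudo-orbit $(p_n)_{n\in\Z}$ \emph{respects} $\mathscr L$ if $p_{n+1}$ lies in the leaf of $f(p_n)$, within leafwise distance $\delta$ of it. The foliation is \emph{plaque expansive} if there is $\delta>0$ with the following property. Whenever two such pseudo-orbits satisfy $d(p_n,q_n)\leq\delta$ for all $n$, the points $p_0$ and $q_0$ lie in a common plaque.

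Normally hyperbolic $C^1$ foliations are plaque expansive \cite[Theorem 7.2]{HPS}. Our foliations are only Lipschitz, so we include the short adaptation of that argument.

\begin{prop}\label{prop:plaque}
The foliations \eqref{eq:foliations} are plaque expansive for $f_k$.
\end{prop}

\begin{proof}
First let $(p_n)_{n\geq0}$ and $(q_n)_{n\geq0}$ be $\delta$-pseudo-orbits of $\varphi_T$ that respect $\F$, with $d(p_n,q_n)\leq\delta$. Fix a smooth vector field on $M$ transverse to $\F$. Let $\beta_n$ be the short arc along this field from $p_n$ to the plaque of $q_n$, and put
$$
	D_n=\left|\int_{\beta_n}\omega\right| .
$$
The numbers $D_n$ are bounded.

If $\delta$ is small, the arcs $\varphi_T(\beta_n)$ and $\beta_{n+1}$ lie in a common chart from Proposition~\ref{prop:glue}(\ref{g:charts}), and they join the same two plaques of this chart. So $F_i$ changes by the same amount along both. Both arcs are transverse to $\F$, so $\omega$ has constant sign along each. Since $C_0^{-1}\leq m_i\leq C_0$, we obtain
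$$
	D_{n+1}\geq C_0^{-2}\left|\int_{\varphi_T(\beta_n)}\omega\right|=C_0^{-2}e^TD_n\geq2D_n ,
$$
by \eqref{eq:T}. Hence $D_0=0$, and $p_0$ and $q_0$ lie in a common plaque of $\F$.

Now take two nearby pseudo-orbits of $f_k=\varphi_T\times\varphi_{-T}$. If they respect $\F\times M$, apply the above to their first coordinates. If they respect $M\times\F$, apply it to their second coordinates read backward in time. These are pseudo-orbits of $\varphi_T$ that respect $\F$, with $\delta$ multiplied by a constant. If they respect $\F\times\F$, apply it to both coordinates.
\end{proof}

\end{document}
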